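\documentclass{amsart}
\usepackage{amssymb}
\newtheorem{thm}{Theorem}
\newtheorem{lem}{Lemma}
\newtheorem{fact}{}[section]
\newcommand{\ot}{\otimes}
\newcommand{\g}{\mathfrak g}
\newcommand{\CC}{\mathcal C}
\newcommand{\DD}{\mathcal D}
\newcommand{\WW}{\mathcal W}
\newcommand{\Aa}{\mathcal A}
\newcommand{\la}{\lambda}
\newcommand{\ka}{\kappa}
\newcommand{\al}{\alpha}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Alt}{Alt}
\DeclareMathOperator{\tr}{tr}

\begin{document}
\title{The fusion categories of Lie type at large level}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section*{Introduction}
Let $V_n$ be the simple $SL(2)$-module of dimension $n+1$, so that
$$V_1\ot V_n\cong V_{n+1}\oplus V_{n-1}.$$
Suppose that a fusion category obeys this rule, truncated by $V_{\ell-1}=0$. The projections $p,p'$ onto the trivial summand in the first two and in the last two factors of $V_1^{\ot3}$ satisfy $pp'p=(q+q^{-1})^{-2}p$, with $q^2$ of order $\ell$. This scalar and one further sign determine the category \cite{FK}.

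Now let $\g$ be any complex simple Lie algebra, with weight lattice $P$ and root lattice $Q$. For a primitive $2\ell$-th root of unity $q$, the quantum group of $\g$ gives a fusion category $\CC(q)$. Its fusion rules depend only on $\g$ and $\ell$, and the Verlinde rules of all Wess--Zumino--Witten models arise in this way. Multiplying the associator by a $3$-cocycle $\omega$ on $P/Q$ gives a category $\CC(q)^\omega$ with the same rules. The reconstruction problem asks whether every fusion category with these rules is of this form.

Kazhdan and Wenzl \cite{KW} proved this in type $A$. In the other types, the results known to us assume more structure. Tuba and Wenzl \cite{TW} treated braided categories with the fusion rules of $O(N)$ and $Sp(N)$ and their truncations. Copeland \cite{Co} and Martirosyan and Wenzl \cite{MW} treated ribbon categories for $SO(N)$ and $G_2$, respectively. Morrison, Peters and Snyder \cite{MPS} recognized $G_2$ among pivotal categories generated by a trivalent vertex. The untruncated form of the question is raised in \cite{NY}.

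We solve the problem for every $\g$ and all but finitely many $\ell$: \emph{there is $\ell_0(\g)$ such that, for $\ell\ge\ell_0(\g)$, every fusion category with these fusion rules is equivalent to some $\CC(q)^\omega$} (Theorem \ref{main}). No braiding, pivotal structure or unitary structure is assumed. The proof gives no explicit value of $\ell_0(\g)$, and it leaves the smaller values of $\ell$ open.

The plan resembles that of Ph\`ung H\^o Hai's work on the homological determinant \cite{Ha}. He proves a non-vanishing statement by tensoring with a large simple object and comparing multiplicities. He settles one special value of the parameter by means of Deligne's fibre functor \cite{De}, and then passes to almost all values. Our special value is $\ell=\infty$. In \S\ref{s2} we tensor with large simple objects to show that certain entries of the associator do not vanish. Deligne's theorem does not apply without a symmetry, but these entries suffice to build a fibre functor directly (\S\ref{s3}). An ultraproduct then shows that, for large $\ell$, our category agrees with a quantum group on short tensor products. To go from short products to all of them, we give a procedure for evaluating closed diagrams which uses only relations of bounded size, with a bound independent of $q$ (\S\ref{s4}).

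\section{Fusion rules and the associated quantum groups}\label{s1}
Let $\al_i$ be the simple roots, $\varpi_i$ the fundamental weights, $\rho=\sum\varpi_i$, and $P^+$ the set of dominant weights. Put $\la_i=\langle\la,\al_i^\vee\rangle$, $a_{ij}=\langle\al_j,\al_i^\vee\rangle$ and $Q^+=\sum\mathbb N\al_i$. We call $|\la|=\langle\la,2\rho^\vee\rangle$ the \emph{height} of $\la$. Short roots have $(\al,\al)=2$, and $d_i=(\al_i,\al_i)/2$. The classical fusion rules are given by the following formula \cite{PRV}.

\begin{fact}\label{prv}
Let $N$ be a finite-dimensional $\g$-module and $L(\la)$ the simple module of highest weight $\la$. The multiplicity of $L(\ka)$ in $N\ot L(\la)$ is the dimension of $\{x\in N_{\ka-\la}:E_j^{\la_j+1}x=0\mbox{ for all }j\}$.
\end{fact}

In particular, $L(a+b-n\al_i)$ occurs in $L(a)\ot L(b)$ once if $0\le n\le\min(a_i,b_i)$, and not at all otherwise.

Let $\theta_\ell$ be the highest root if $\max d_i$ divides $\ell$, and the highest short root otherwise. Put
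$$\Lambda_\ell=\{\la\in P^+:(\la+\rho,\theta_\ell)<\ell\},\qquad
\partial\Lambda_\ell=\{\la\in P^+:(\la+\rho,\theta_\ell)=\ell\},$$
and $\Lambda_\infty=P^+$. We always take $\ell$ so large that $\Lambda_\ell$ contains the $\varpi_i$. For $q\ne0,-1$, let $\ell(q)$ be the order of $q^2$, with the convention $\ell(1)=\infty$.

We use finite-dimensional type 1 modules over Lusztig's quantum group at $q$; for $q=1$ these are $\g$-modules. They form a ribbon category. Let $\Delta(\la)$ and $\nabla(\la)$ be the Weyl and dual Weyl modules. A module is \emph{tilting} if it has filtrations by both kinds. The next two statements are standard \cite{Lu,AP,Sa}.

\begin{fact}\label{weyl}
Morphisms $\Delta(\la)\to N$ correspond to vectors in $N_\la$ killed by all $E_i^{(n)}$, $n>0$. Morphisms $N\to\nabla(\la)$ correspond to functionals on $N_\la$ vanishing on the images of all $F_i^{(n)}$, $n>0$. Over the negative part of the quantum group, $\Delta(\la)$ has one generator $v_\la$ and the defining relations $F_i^{(n)}v_\la=0$, $n>\la_i$. One has $\dim\Hom(\Delta(\la),\nabla(\mu))=\delta_{\la\mu}$ and ${\rm Ext}^1(\Delta(\la),\nabla(\mu))=0$. Tensor products of tilting modules are tilting. If $N$ is tilting and $N_{\ge m}$ is the submodule generated by the weight spaces of height $\ge m$, then $N_{\ge m}/N_{\ge m+1}$ is a direct sum of modules $\Delta(\la)$ with $|\la|=m$.
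\end{fact}

A morphism $f$ is \emph{negligible} if the quantum trace of $gf$ vanishes for every $g$ in the opposite direction. Let $\CC(q)$ be the category of tilting modules modulo negligible morphisms.

\begin{fact}\label{ver}
Let $\ell=\ell(q)$. The modules $\Delta(\la)$, $\la\in\Lambda_\ell$, are simple and tilting. The category $\CC(q)$ is semisimple and rigid, and these are its simple objects. Its fusion rules depend only on $\ell$. There is a homomorphism from the representation ring of $\g$ onto its Grothendieck ring which sends $L(\la)$ to $\Delta(\la)$ for $\la\in\Lambda_\ell$, and to $0$ for $\la\in\partial\Lambda_\ell$. For $\ell=\infty$, it is the category of all modules.
\end{fact}

\noindent{\sc Definition.} Let $k$ be an algebraically closed field of characteristic zero. A \emph{category of type $(\g,\ell)$} is a semisimple rigid $k$-linear monoidal category whose simple objects $V_\la$, $\la\in\Lambda_\ell$, satisfy $\End(V_\la)=k$ and the fusion rules of \ref{ver}.

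\smallskip

Such a category is graded by $P/Q$, so it can be twisted by $3$-cocycles on $P/Q$. Reversing the arrows, or the order of the tensor product, gives categories $\CC^{\rm op}$ and $\CC^{\rm rev}$ of the same type. We suppress associators. Equivalences are linear and monoidal, and they preserve the labels $\la$.

\section{The non-vanishing theorem}\label{s2}
In this section and the next, $\CC$ has type $(\g,\infty)$. By the weights and the dimension of an object we mean those of the corresponding $\g$-module. Choose
$$T_{a,b}:V_{a+b}\to V_a\ot V_b,\qquad S_{a,b}:V_a\ot V_b\to V_{a+b},\qquad S_{a,b}T_{a,b}=1.$$
Fix $i$ and write $\al=\al_i$, $\zeta=\varpi_i$, $Z=V_\zeta$. For $a_i,b_i\ge1$, choose non-zero morphisms
$$\tau_{a,b}:V_{a+b-\al}\to V_a\ot V_b,\qquad \sigma_{a,b}:V_a\ot V_b\to V_{a+b-\al}.$$
Subscripts are omitted when the context determines them.

For dominant $a^1,\dots,a^n$, put
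$$D(a^1,\dots,a^n)=\Hom(V_{a^1+\dots+a^n-\al},V_{a^1}\ot\cdots\ot V_{a^n}).$$
For an interval $I$ of positions, let $p_I$ be the idempotent on this space which projects the product of the factors in $I$ onto its isotypic part of highest weight $\sum_{s\in I}a^s-\al$. The kernel of $p_I$ is the space $D$ of the sequence in which the entries in $I$ are replaced by their sum. If $a_i,b_i,c_i\ge1$, then $D(a,b,c)$ is a plane, and $p=p_{[1,2]}$ and $p'=p_{[2,3]}$ have rank one.

\begin{thm}\label{nonvan}
If $a_i,b_i,c_i\ge1$, the images and kernels of $p$ and $p'$ are four distinct lines in $D(a,b,c)$.
\end{thm}

We need two lemmas. A statement holds for \emph{deep} $\la$ if it holds once all $\la_j$ exceed a bound depending on the objects involved. It holds for \emph{remote} $\la$ if this is required only for $j\ne i$.

Put $H_V(\ka,\la)=\Hom(V_\ka,V\ot V_\la)$, and give its elements the weight $\ka-\la$. For deep $\la$, its dimension is the multiplicity of this weight in $V$, by \ref{prv}. Morphisms $g:V_{\ka'}\to V_\ka\ot U$ and $h:V_\la\ot U\to V_{\la'}$ define a map
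$$O(g,h):H_V(\ka,\la)\to H_V(\ka',\la'),\qquad x\mapsto(1\ot h)(x\ot1)g.$$
We call $t_\nu=O(T_{\ka,\nu},S_{\la,\nu})$ a \emph{transition}. The highest constituent of a triple product occurs once, so $t_{\nu'}t_\nu$ is a non-zero multiple of $t_{\nu+\nu'}$.

The product $x\cdot y=(1\ot y)x$ identifies $H_{V\ot W}(\ka,\la)$ with $\bigoplus_\eta H_V(\ka,\eta)\ot H_W(\eta,\la)$. If $1=\sum g_sh_s$ decomposes $V_\eta\ot U$ into simple objects, then
\begin{equation}\label{prod}
O(g,h)(x\cdot y)=\sum_s O(g,h_s)x\cdot O(g_s,h)y.
\end{equation}

\begin{lem}\label{growth}
For deep $\la$, every transition $H_V(\ka,\la)\to H_V(\ka+\nu,\la+\nu)$ is bijective.
\end{lem}
\begin{proof}
Let $d_V(\mu)$ be the dimension of the direct limit of the spaces $H_V(\la+\mu,\la)$ along a sequence of weights $\la$ whose coordinates all increase to infinity. Interleaving shows that it does not depend on the sequence. The function $d(V)=\sum_\mu d_V(\mu)$ is additive, and $d(V)\le\dim V$. By (\ref{prod}), transitions on $H_{V\ot W}$ are block triangular with diagonal blocks $t_\nu\ot t_\nu$. Hence $d$ is multiplicative. Also $d(V_a)\ge1$, because no transition kills $T_{a,\la}$.

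Thus $d(V)^n$ is at least the length of $V^{\ot n}$. The simple constituents of $V^{\ot n}$ have dimensions bounded by a polynomial in $n$, so $d(V)=\dim V$. Consequently the transitions along the sequence $n\rho$ are eventually bijective. Any transition starting at a deep $\la$ is a factor of one of these, and all the spaces involved have the same dimension.
\end{proof}

Let $Y\mapsto Y\odot Z$ be the direct summand of the functor $Y\mapsto Y\ot Z$ given by $V_\la\odot Z=V_{\la+\zeta}\oplus V_{\la+\zeta-\al}$, the second term being absent if $\la_i=0$. Inclusion followed by projection gives
$$\Gamma_{V,Y}:(V\ot Y)\odot Z\longrightarrow V\ot(Y\odot Z).$$
For $Y=V_\la$ with $\la$ remote, the two sides are isomorphic. Indeed, by \ref{prv} their multiplicities are those of a triple tensor product over the Levi subalgebra with simple root $\al$.

\begin{lem}\label{remote}
For remote $\la$, the morphism $\Gamma_{V,V_\la}$ is invertible.
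\end{lem}
\begin{proof}
Call $(\eta,\la)$ \emph{singular for $V$} if $\Hom(V_\eta,\Gamma_{V,V_\la})$ is not bijective.

\emph{Step 1: there are no singular pairs with $\la$ deep.} The target of the map is $H_V(\eta,\la+\zeta)\oplus H_V(\eta,\la+\zeta-\al)$. One block of the map is $t_\zeta$, so the image projects onto the first summand. We show that the image contains the second.

Write $\la=\la^0+\nu$ with $\la^0,\nu$ deep, and put $\nu'=\nu+\zeta-\al$, $\ka=\eta-\nu'$. For $x\in H_V(\ka,\la^0)$, consider
$$(1\ot S_{\la^0,\nu}\ot1)(x\ot\tau_{\nu,\zeta})T_{\ka,\nu'}:V_\eta\to V\ot V_\la\ot Z.$$
It lands in $(V\ot V_\la)\odot Z$, because $(1\ot\tau)T$ lands in $(V_\ka\ot V_\nu)\odot Z$. Its image under $\Gamma$ is $(0,s\,t_{\nu'}x)$, where $s$ is defined by $\sigma(S\ot1)(1\ot\tau)=sS_{\la^0,\nu'}$. Now $(S\ot1)(1\ot\tau)T_{\la^0,\nu'}$ is the image of $\tau_{\nu,\zeta}$ under a transition of $\CC^{\rm rev}$. So $s\ne0$ by Lemma \ref{growth}, and $t_{\nu'}$ is surjective by the same lemma.

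\emph{Step 2: tensor products.} Grade the source of $\Gamma_{V\ot W,V_\la}$ by the class in $P/\mathbb Z\al$ of the highest weight of the constituent of $W\ot V_\la$. Grade the target in the same way, using $W\ot(V_\la\odot Z)$. All constituents of $V_\xi\ot Z$ have highest weight in $\xi+\zeta-Q^+$. Hence $\Gamma_{V\ot W,V_\la}$ is block triangular, and its diagonal part is $(1\ot\Gamma_{W,V_\la})\Gamma_{V,W\ot V_\la}$. For remote $\la$, the blocks of both factors are square. Therefore $(\eta,\la)$ is singular for $V\ot W$ if and only if one of the following holds:
\begin{itemize}
\item $(\xi,\la)$ is singular for $W$, for some $\xi$ with $V_\eta\subset V\ot V_\xi$;
\item $(\eta,\xi)$ is singular for $V$, for some $\xi$ with $V_\xi\subset W\ot V_\la$.
\end{itemize}

\emph{Step 3: convexity.} Let $\Sigma(V)$ be the set of $(\mu,n)$ such that $(\la+\zeta+\mu,\la)$ is singular for $V$ for arbitrarily remote $\la$ with $\la_i=n$. For such a pair, $\mu$ or $\mu+\al$ is a weight of $V$, and $n$ is bounded by Step 1. So $\Sigma(V)$ is finite, and it suffices to show that it is empty.

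Let $\mathbb A$ be the affine space of real linear forms $y$ on $P$ with $y(\al)=2$, and put $y^0=y-\al^\vee$. Let $s_V(y)$ be the maximum of $y$ on the weights of $V$, and set
$$h_V(y)=\max\{y(\mu)+n:(\mu,n)\in\Sigma(V)\},\qquad g_V=h_V-s_V,$$
with $\max\emptyset=-\infty$. If a weight $\gamma$ of $W$ maximizes $y\in\mathbb A$, then $\gamma_i\ge0$ and $\gamma+\al$ is not a weight. So $V_{\eta+\gamma}\subset W\ot V_\eta$ for remote $\eta$, by \ref{prv}. Since $W\ot V\cong V\ot W$, Step 2 gives
$$s_W(y)+h_V(y)\le h_{V\ot W}(y)\le\max\{s_V(y)+h_W(y),\ h_V(y)+s_W(y^0)\}.$$
Call $W$ \emph{admissible at $y$} if $s_W(y^0)<s_W(y)$. In that case $g_V(y)\le g_W(y)$ for every $V$.

The object $V_\rho$ is admissible everywhere. Indeed, its extremal weights that maximize $y^0$ are regular and are permuted by the reflection in $\al$, so one of them has $\gamma_i>0$. An object $W$ is also admissible at $y$ if $y$ has a unique maximizing weight $\gamma$ and $\gamma_i>0$. This is because $t\mapsto s_W(y^0+t\al^\vee)$ is convex and even, with slope $\gamma_i$ at $t=1$.

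Suppose that some $\Sigma(V)$ is non-empty. Then $g=g_{V_\rho}$ is finite and continuous, and $g(y)=g_W(y)$ whenever $W$ is admissible at $y$. Let $y\in\mathbb A$ vanish on at most one positive root. Choose $w$ in the Weyl group with $y(w\al_j)\ge0$ for all $j$. Put $\ka=\rho-\varpi_j$ if $y(w\al_j)=0$, and $\ka=\rho$ if there is no such $j$. Then $w\ka$ is the only weight of $V_\ka$ maximizing $y$. Moreover $(w\ka)_i>0$, since $w^{-1}\al$ is a positive root other than $\al_j$. So near $y$ the function $g$ differs from $h_{V_\ka}$ by a linear function, and is therefore convex.

The excluded forms have codimension two, so by continuity $g$ is convex on $\mathbb A$. It is bounded above by the largest $n$ occurring in $\Sigma(V_\rho)$. Hence it is constant.

On the other hand, no $(\mu,n)\in\Sigma(V_\rho)$ has $\rho-\mu\in\mathbb Z\al$. For such $\mu$, the whole isotypic part of $V_\rho\ot V_\la\ot Z$ lies in both the source and the target of $\Gamma$, and $\Gamma$ is the identity on it. So every $\rho-\mu\in Q^+$ involves a simple root other than $\al$. Thus $g(y)\to-\infty$ when $y(\al_j)\to+\infty$ for all $j\ne i$, a contradiction.
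\end{proof}

\begin{proof}[Proof of Theorem \ref{nonvan}]
By rigidity there is an object $V$ with $\Hom(-,V\ot Y)=\Hom(Z\ot-,Y)$. Take a remote $\la$ with $\la_i=0$, and put $b=\la-\zeta+\al$, so that $b_i=1$. The source of $\Hom(V_\la,\Gamma_{V,V_\la})$ is the line
$$\Hom(V_\la,V_b\ot Z)\ot\Hom(Z\ot V_b,V_\la),$$
and the map sends $\tau\ot\sigma$ to $S_{\la,\zeta}(\sigma\ot1)(1\ot\tau)$. By Lemma \ref{remote} this is non-zero, that is, $pp'\ne0$ on $D(\zeta,b,\zeta)$. The same argument in $\CC^{\rm op}$ gives $p'p\ne0$.

Up to isomorphism, the triple $(D(a,b,c),p,p')$ depends only on $a_i,b_i,c_i$. Indeed, let $\nu_i=0$, so that $V_{\nu+\xi-\al}$ never occurs in $V_\nu\ot V_\xi$. Then $D(\nu,a,b,c)$ is identified with both $D(\nu+a,b,c)$ and $D(a,b,c)$, compatibly with $p,p'$. Likewise $D(a,\nu,b,c)$ is identified with $D(a+\nu,b,c)$ and $D(a,\nu+b,c)$. The last entry is treated like the first. So it suffices to consider multiples of $\zeta$.

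The space $D_n=D(\zeta,\dots,\zeta)$, with $n$ entries, has dimension $n-1$. Write $p_{[s,s+1]}=u_su_s^*$, with a vector $u_s$ and a covector $u_s^*$. Then $u_s^*(u_t)$ is zero for $|s-t|\ge2$ by weights, and non-zero for $|s-t|=1$ by the above. View $D_n$ as the image of $p_{[1,n]}$ in $D_{n+1}$. The matrix $(u_{s+1}^*(u_t))_{s,t<n}$ is triangular with non-zero diagonal. So $u_1,\dots,u_{n-1}$ is a basis of $D_n$, and similarly the $u_s^*$ form a basis of its dual. Hence the matrix $(u_s^*(u_t))$ is invertible on every interval of indices.

Let $a,b,c$ now be positive integers with sum $n$. The plane $D(a\zeta,b\zeta,c\zeta)$ is the common kernel of the $u_s^*$ with $s\ne a,a+b$. In it, the kernels of $p$ and $p'$ are those of $u_a^*$ and $u_{a+b}^*$, so they are distinct. By the invertibility just proved, the images are spanned by vectors of the form
$$u=u_a+\sum_{s<a+b,\ s\ne a}x_su_s,\qquad u'=u_{a+b}+\sum_{s>a,\ s\ne a+b}x_s'u_s,$$
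so they are distinct too. If $u_{a+b}^*(u)=0$, the equations $u_s^*(u)=0$ for $s=a+b,\dots,a+1$ successively kill the coefficients of $u_{a+b-1},\dots,u_a$. This is absurd, so $p'u\ne0$. Symmetrically $pu'\ne0$.
\end{proof}

\section{The case $\ell=\infty$}\label{s3}
We now construct a fibre functor on $\CC$. Recovering a quantum group from the morphisms $T$ and $\tau$ is an idea of Kazhdan and Lusztig \cite{KL}. It was developed by Neshveyev and Tuset \cite{NT}, who also exploit the planes $D(a,b,c)$.

\subsection*{Normalization}
Define a $3$-cocycle $\Omega$ on $P^+$ by
$$(T_{a,b}\ot1)T_{a+b,c}=\Omega(a,b,c)(1\ot T_{b,c})T_{a,b+c}.$$
Since $P^+$ is a free commutative monoid, the class of $\Omega$ is determined by its antisymmetrization $\Alt\Omega\in\Hom(\bigwedge^3P,k^*)$.

Let $\nu_i=0$, $a_i\ge1$ and $b=2a-\al$. Move $V_\nu$ across $V_a^{\ot3}$ using $T_{a,\nu}S_{\nu,a}$ three times. This gives an automorphism
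$$D(a,a,a)\cong D(\nu,a,a,a)\to D(a,a,a,\nu)\cong D(a,a,a).$$
It commutes with $p$ and $p'$, so it is a scalar by Theorem \ref{nonvan}. Its eigenvalues on $(\tau\ot1)T_{b,a}$ and $(1\ot\tau)T_{a,b}$ are $s_0s(b,a)$ and $s_0s(a,b)$. Here $s_0\ne0$ is the analogous scalar for $D(a,a)$, and
$$s(a,b)=\Omega(a,\nu,b)\,\Omega(\nu,a,b)^{-1}\Omega(a,b,\nu)^{-1}.$$
Hence $\Alt\Omega(\nu,a,b)=1$, and so $\Alt\Omega(\nu,a,\al_i)=1$. The weights $a$ generate $P$, and $\nu$ can be any $\varpi_j$ with $j\ne i$. Therefore $\Alt\Omega(\cdot,\cdot,\al_i)=1$ for all $i$, and $\Alt\Omega$ factors through $\bigwedge^3(P/Q)$. This group is zero, since $P/Q$ is generated by two elements. So we may rescale $T$ and $S$ to make $\Omega=1$.

The transitions now form a direct system. Put
$$M(V)_\mu=\varinjlim_\la H_V(\la+\mu,\la),\qquad M(V)=\bigoplus_\mu M(V)_\mu.$$
By Lemma \ref{growth}, $M(V)$ has the same character as $V$. Let $v_a\in M(V_a)$ be the class of the $T_{a,\la}$.

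For $g:V_{\ka'}\to V_\ka\ot V_\nu$ and $g':V_{\ka''}\to V_{\ka'}\ot V_{\nu'}$, put $g*g'=(1\ot S)(g\ot1)g'$. This product is associative, $T*T=T$, and $O(g',S)O(g,S)=O(g*g',S)$. By Theorem \ref{nonvan}, $\tau*T$ and $T*\tau$ are non-zero when $\ka_i,\nu_i,\nu'_i\ge1$. It follows that $\tau_{\ka,\nu}$ spans the line $M(V_\ka)_{\ka-\al}$. It also follows that the maps $g\mapsto T*g$ make these lines, for $\ka_i\ge1$, an inverse system of isomorphisms over a directed set. A non-zero element of its limit normalizes all the $\tau$ so that
$$\tau*T=\tau=T*\tau.$$
Dually, put $h*h'=h'(h\ot1)(1\ot T)$ and normalize the $\sigma$ so that $\sigma*S=\sigma=S*\sigma$. Do this for each $i$, writing $\tau^i,\sigma^i$. Then
$$F_i=O(\tau^i,S),\qquad E_i=O(T,\sigma^i)$$
are well-defined natural operators on $M(V)$, of degrees $-\al_i$ and $\al_i$.

\subsection*{The relations}
Compute $E_jF_i$ and $F_iE_j$ on $H_V(\ka,\la)$, using $V_\rho$ at both steps. Each has the form $O(g,h)$ with $U=V_\rho\ot V_\rho$. A summand $V_{2\rho-\beta}$ of $U$ contributes only if $\beta\le\al_i$ and $\beta\le\al_j$. The summand with $\beta=0$ contributes $O(\tau^i,\sigma^j)$ to both products. For $i=j$, the summand with $\beta=\al_i$ contributes a transition multiplied by a function of $\ka$ and a function of $\la$. These functions do not depend on $V$. Hence
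\begin{equation}\label{comm}
[E_i,F_j]=\delta_{ij}\varphi_i(\mu)\quad\mbox{on }M(V)_\mu,
\end{equation}
where $\varphi_i(\ka-\la)=A(\ka)B(\la)-A'(\ka)B'(\la)$ whenever $\la$ is deep relative to $\ka-\la$.

Every $3\times3$ matrix $(\varphi_i(\ka^s-\la^t))$ is therefore singular, as one sees by translating all six weights deep into $P^+$. So the translates of $\varphi_i$ span a space of dimension at most two. Thus $\varphi_i$ is a combination of two characters of $P$, or a character times an affine function.

For dominant $a$ we have $E_iF_iv_a=\varphi_i(a)v_a$. This vanishes if $a_i=0$, by weights. If $a_i\ge1$, it is represented by $(1\ot\sigma)(\tau\ot1)T$, which is non-zero by Theorem \ref{nonvan}. After rescaling $\sigma^i$ by a constant, we conclude that
$$\varphi_i(\mu)=\chi_i(\mu)[\mu_i]_{q_i},\qquad [n]_q=\frac{q^n-q^{-n}}{q-q^{-1}},$$
where $\chi_i$ is a character and $q_i$ is $\pm1$ or not a root of unity. We may invert $q_i$. We may also change its sign, multiplying $\chi_i(\mu)$ by $(-1)^{\mu_i}$ and $\sigma^i$ by $-1$. Taking the trace of $[E_i,F_i]$ on the weight spaces $\varpi_i$ and $\varpi_i-\al_i$ of $M(V_{\varpi_i})$ gives $\chi_i(\al_i)=1$.

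Let $a_{ij}\in\{0,-1\}$, and put $n=1-a_{ij}$, $d=-a_{ji}$, $\epsilon=\chi_i(\al_j)\chi_j(\al_i)$. Take $q_i\ne-1$ for the moment, and let characters act on weight spaces by their values. The operators $E_i\chi_i^{-1}$ and $F_i$ make $M(V)$ a $U_{q_i}(\mathfrak{sl}_2)$-module. If $f$ is a character with $f(\al_i)=\chi_i(\al_j)$, then $F_jf$ commutes with $E_i\chi_i^{-1}$. So it is a highest weight vector of weight $n-1$ in the finite-dimensional module $\End M(V)$, whence
$$\sum_r(-1)^r{n\brack r}_{q_i}F_i^{n-r}(F_jf)F_i^r=0.$$
Apply this to $v_a$ with $a$ deep, and then apply $E_j$. Since $F_i^nv_a\ne0$, we get
$$\sum_r(-1)^r{n\brack r}_{q_i}\epsilon^{-r}[m+rd]_{q_j}=0\qquad\mbox{for all large }m.$$
For $n=1$ this says $\epsilon=1$. For $n=2$, compare it with the identity $[m]-(q_j^d+q_j^{-d})[m+d]+[m+2d]=0$. The sequences $[m+d]$ and $[m+2d]$ are linearly independent, so
$$\epsilon^2=1,\qquad q_i+q_i^{-1}=\epsilon(q_j^d+q_j^{-d}).$$

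Start at a short simple root, call its parameter $q$, and choose its sign at will, subject to $q\ne-1$. Move outwards along the Dynkin tree. Each new vertex $i$ has $a_{ij}=-1$ for the preceding vertex $j$. Adjusting $q_i$ by a sign and an inversion at each step, we arrive at
\begin{equation}\label{par}
q_i=q^{d_i},\qquad\chi_i(\al_i)=1,\qquad\chi_i(\al_j)\chi_j(\al_i)=1.
\end{equation}

\subsection*{The twist}
Choose characters $f_j$ of $P$ with $f_j(\al_i)=\chi_i(\al_j)$ for $i<j$ and $f_j(\al_i)=1$ for $i\ge j$. Put $e_i=(f_i\chi_i)^{-1}$. By (\ref{par}), $e_i(\al_j)f_j(\al_i)=1$ for all $i,j$. So (\ref{comm}) is equivalent to the usual relations $[E_i',F_j']=\delta_{ij}[\mu_i]_{q_i}$ for $E_i'=E_ie_i$ and $F_i'=F_if_i$.

These relations have a unique simple graded module of highest weight $a$, namely $\Delta(a)$. It is a subquotient of $M(V_a)$, and so equals $M(V_a)$ by dimension. Let $\DD$ be the category of graded spaces with operators $E_i,F_i$ whose rescalings $E_i',F_i'$ define an object of $\CC(q)$. Then $M:\CC\to\DD$ is an equivalence of linear categories.

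On a tensor product of objects of $\DD$, let $E_i$ and $F_i$ act by
$$E_i\ot K_i^++1\ot E_i,\qquad F_i\ot1+K_i^-\ot F_i,\qquad K_i^\pm(\mu)=\chi_i(\mu)q_i^{\pm\mu_i}.$$
Fix representatives of $P/Q$, including $0$. Define $\psi:P\times P\to k^*$ to be $1$ on pairs of representatives, and extend it by
$$\psi(\mu+\al_i,\nu)=f_i(\nu)^{-1}\psi(\mu,\nu),\qquad\psi(\mu,\nu+\al_i)=e_i(\mu)\psi(\mu,\nu).$$
The two rules are compatible because $e_i(\al_j)f_j(\al_i)=1$. They say that multiplication by $\psi$ is an isomorphism from the usual tensor product of the rescaled modules to the rescaling of the tensor product just defined. They also show that the coboundary of $\psi$ is $Q$-periodic in each variable. Hence $\DD$ is a monoidal category equivalent to $\CC(q)^\omega$, for a $3$-cocycle $\omega$ on $P/Q$.

\subsection*{The monoidal structure}
Let $v_a^*$ be the functional of highest weight on $M(V_a)$ with $v_a^*(v_a)=1$. We use two observations.

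(i) Let $N,N'\in\DD$, and let $\pi:N\to N'$ be linear of degree $-a$ and commute with all $F_i$. If $a$ is not dominant, then $\pi=0$. If $a$ is dominant, then $\pi=(1\ot v_a^*)J$ for a unique morphism $J:N\to N'\ot M(V_a)$. In $\CC(q)$ this is Frobenius reciprocity for the negative Borel subalgebra. It carries over to $\DD$ because $\psi(\cdot,a)^{-1}\pi$ commutes with the $F_i'$.

(ii) Let $N,N'$ be finite-dimensional graded spaces equipped only with operators $E_i$. If a graded map $J:N\to N'\ot M(V_a)$ commutes with the $E_i$ and $(1\ot v_a^*)J=0$, then $J=0$. Otherwise, among all elements of the image, choose a non-zero component of the greatest possible height in the second factor. It is killed by every $1\ot E_i$, so it lies in $N'\ot v_a$, a contradiction.

The maps $z\mapsto(1\ot S_{a,\la})z$ from $H_{V\ot V_a}(\ka,\la)$ to $H_V(\ka,a+\la)$ commute with every $O(g,S)$. They define $\pi_V:M(V\ot V_a)\to M(V)$, which commutes with the $F_i$ and equals $v_a^*$ for $V=\mathbf 1$. By (i) and semisimplicity we obtain natural morphisms
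$$J_{V,U}:M(V\ot U)\to M(V)\ot M(U).$$

Filter $M(V\ot W)$ by the spans of the classes of $x\cdot y$, where the weight of $x$ has height at least a given number. By (\ref{prod}), the associated graded space is $M(V)\ot M(W)$. Again by (\ref{prod}), $E_i$ preserves the filtration and induces $1\ot E_i$. Moreover $\pi_{V\ot W}(x\cdot y)=x\cdot\pi_W(y)$. Applying (ii) to the quotients of this filtration shows that $J_{V\ot W,U}$ preserves it. Applying (ii) to the associated graded spaces shows that $J_{V\ot W,U}$ induces $1\ot J_{W,U}$. Taking $W=\mathbf 1$, we see that $J_{V,U}$ induces the identity, so it is invertible.

Both $(J_{V,W}\ot1)J_{V\ot W,U}$ and $(1\ot J_{W,U})J_{V,W\ot U}$ now induce $1\ot J_{W,U}$. So they differ by an automorphism $\Phi$ of $M(V)\ot M(W)\ot M(U)$ such that $\Phi-1$ strictly raises the height in the first factor. If $\Phi\ne1$, the lowest order term of $\Phi-1$ commutes with all $F_i\ot1$. Its homogeneous matrix coefficients are then operators on $M(V)$ which commute with the $F_i$ and have degrees of positive height. They vanish by (i). Hence $\Phi=1$, and $M$ is monoidal. We have proved:

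\begin{thm}\label{infty}
Every category of type $(\g,\infty)$ over $k$ is equivalent to some $\CC(q)^\omega$, where $q\in k^*$ is $1$ or not a root of unity. If $q\ne1$, one may replace $q$ by $-q$ after changing $\omega$.
\end{thm}

\section{The case $\ell$ large}\label{s4}
The ground field is now $\mathbb C$. Consider words in letters $X_i$, one for each $\varpi_i$. The weight of a word $w$ is the sum of the weights of its letters, and $|w|$ is the height of this weight. For each dominant $\la$, fix a word $x_\la$ of weight $\la$.

Reading words as tensor products of the $\Delta(\varpi_i)$ gives a strict ribbon category $\WW(q)$, whose morphisms are all module maps. We can also read words in any category $\CC$ of type $(\g,\ell)$. Every simple object of $\CC$ is a summand of a word, so the resulting category of words determines $\CC$.

Let $n_0$ be the largest dimension of a fundamental $\g$-module, and put $N=(n_0+1)|\rho|$. Assume that $\Lambda_{\ell(q)}$ contains all dominant weights of height at most $N$. Then words of height at most $N$ are semisimple modules.

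A \emph{move} is an expression $1\ot f\ot1$ of one of three kinds. In a \emph{crossing}, $f$ is the braiding of two letters or its inverse. In a \emph{descent} or an \emph{ascent}, $f:w\to w'$ is any morphism with $|w|,|w'|\le N$, and with $|w'|<|w|$ or $|w'|>|w|$, respectively. A \emph{diagram} is a composable sequence of moves, and a \emph{braid} is a diagram made of crossings. The height of a diagram is the largest height of a word in it.

The proof of the next lemma follows the light ladders of Elias \cite{El} and the cellular bases of Andersen, Stroppel and Tubbenhauer \cite{AST}. What matters for us is that $N$ is independent of $q$.

\begin{lem}\label{gen}
Every morphism $w\to w'$ in $\WW(q)$ is a linear combination of diagrams of height at most $\max(|w|,|w'|)$.
\end{lem}
\begin{proof}
The highest weight line of $x_\ka$ gives morphisms $\Delta(\ka)\hookrightarrow x_\ka\to\nabla(\ka)$. Call a morphism \emph{descending} if it is a combination of diagrams without ascents.

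We first show that, for a letter $X$, every morphism $\xi:X\ot\Delta(\la)\to\nabla(\ka)$ is induced by a descending morphism $Xx_\la\to x_\ka$. By \ref{weyl}, evaluation on $X\ot v_\la$ identifies such $\xi$ with the vectors of weight $\la-\ka$ in $X^*$ killed by all $F_i^{(n)}$ with $n>\la_i$. This condition is empty when $\la_i\ge n_0$. Put $\la^0=\sum\min(\la_i,n_0)\varpi_i$, $\nu=\la-\la^0$ and $\ka^0=\ka-\nu$.

If $\xi\ne0$, then $\ka^0$ is dominant, and the same vector defines a morphism $X\ot\Delta(\la^0)\to\nabla(\ka^0)$. By semisimplicity, it is induced by some $f:Xx_{\la^0}\to x_{\ka^0}$. Either $f$ is a descent, or $\ka-\la$ is the highest weight of $X$ and we can take $f$ to be a multiple of a braid. Compose $f\ot1_{x_\nu}$ with braids that reorder the letters. The result induces a non-zero multiple of $\xi$.

Next we show that every $\xi:w\to\nabla(\ka)$ lifts to a descending morphism $w\to x_\ka$. Use induction on the length, and write $w=Xu$. By induction there are descending morphisms $D_s:u\to x_{\la^s}$ which lift bases of all the spaces $\Hom(u,\nabla(\la))$. By \ref{weyl}, those with $|\la^s|=m$ kill $u_{\ge m+1}$ and identify $u_{\ge m}/u_{\ge m+1}$ with $\bigoplus\Delta(\la^s)$. Take the largest $m$ such that $\xi$ is non-zero on $X\ot u_{\ge m}$. By the first step, there are descending $D_s'$ such that $\sum D_s'(1\ot D_s)$ induces $\xi$ on this submodule. Subtract it and repeat with a smaller $m$.

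With the arrows reversed, the same argument extends every $\Delta(\ka)\to w'$ to a combination of diagrams $x_\ka\to w'$ without descents.

Finally let $f:w\to w'$ be non-zero, and let $\ka$ be a weight of greatest height in its image. Choose a basis of the $\ka$-weight space of the image. By \ref{weyl}, its vectors define morphisms $\Delta(\ka)\to w'$, and its coordinate functionals composed with $f$ define morphisms $w\to\nabla(\ka)$. Extend and lift these as above, and subtract from $f$ the sum of the resulting composites $w\to x_\ka\to w'$. This kills $f$ in weight $\ka$ and otherwise changes it only in weights of smaller height. The process ends after finitely many steps.
\end{proof}

Let $\CC$ have type $(\g,\ell)$. We say that $\CC$ \emph{agrees with $q$ on short words} if there are linear isomorphisms
$$\phi:\Hom_{\WW(q)}(w,w')\to\Hom_\CC(w,w'),\qquad |w|,|w'|\le2N,$$
which preserve identities, composition, and those tensor products that stay in this range.

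Assume this. Replacing each move $1\ot f\ot1$ by $1\ot\phi(f)\ot1$ gives every diagram, of any height, a value in $\CC$ as well as in $\WW(q)$. Let $\Aa$ be the monoidal category whose objects are words and whose morphisms are the linear combinations $f=(f_\WW,f_\CC)$ of these pairs of values.

A linear relation among diagrams of height at most $2N$ which holds in $\WW(q)$ also holds in $\Aa$. This covers the invertibility of crossings, and the relations which pass a letter over or under the morphism $f$ of a move. So $\Aa$ is braided. It also covers the zigzag identities for the left and right dualities of letters. So $\Aa$ is rigid, and closing up a diagram defines a trace $\tr$ in $\Aa$ whose first component is the quantum trace.

\begin{lem}\label{eval}
The endomorphisms of the empty word in $\Aa$ are the scalars. In other words, every closed diagram has the same value in $\WW(q)$ and in $\CC$.
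\end{lem}
\begin{proof}
A \emph{peak} of height $h$ is a diagram $dbu$, where $u$ is an ascent, $b$ is a possibly empty braid on words of height $h$, and $d$ is a descent. We claim that in $\Aa$ a peak is a combination of diagrams of height less than $h$. The lemma follows by induction on the height, since a closed diagram of positive height attains that height only inside peaks.

We prove the claim by induction on the number of crossings in $b$. The two crossings $XX'\to X'X$ agree on the highest constituent up to a non-zero scalar $s$. The other constituents are summands of words of smaller height. So in $\Aa$ we have
$$c_{X,X'}=s\,c_{X',X}^{-1}+\sum u'd',$$
with ascents $u'$ and descents $d'$. Thus switching a crossing of $b$ multiplies the peak by a non-zero scalar, up to terms $(db_2u')(d'b_1u)$. These are composites of two peaks with fewer crossings, to which the induction applies. We may therefore switch crossings freely.

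Call a strand of $b$ \emph{active} if it is an output of the morphism in $u$ or an input of the morphism in $d$. Make the active strands pass over all the others. By naturality of the braiding we can then slide them to the left, and
$$dbu=b''(D\ot b_0)b'.$$
Here $D$ is a peak on the active strands, $b_0$ is a braid on the other strands, and $b',b''$ are braids on words of height less than $h$.

The height $h_0$ of $D$ is at most $2N$, and its source and target have heights less than $h_0$. By Lemma \ref{gen}, $D$ is a combination in $\WW(q)$ of diagrams of height less than $h_0$. This relation has height at most $2N$, so it holds in $\Aa$. Substituting it, and performing $b_0$ first, proves the claim.
\end{proof}

The passage from an evaluation of closed diagrams to a comparison of categories is familiar from skein theory; see \cite{Ku,MPS}. Here we must also determine the order of $q$, on which short words give no upper bound.

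\begin{lem}\label{local}
There is $\ell_1$, depending only on $\g$, with the following property. Let $\CC$ have type $(\g,\ell)$ and agree with $q$ on short words, where $\ell_1\le\ell<\infty$ and $\ell_1\le\ell(q)\le\infty$. Then $\ell(q)=\ell$, and $\CC$ is equivalent to $\CC(q)$.
\end{lem}
\begin{proof}
For $f$ in $\Aa$, let $\bar f$ be the image of $f_\WW$ in $\CC(q)$. By Lemma \ref{gen}, the functors $f\mapsto f_\WW$ and $f\mapsto\bar f$ are full. If $f_\CC=0$, then $\tr(gf)=0$ for all $g$ by Lemma \ref{eval}, so $\bar f=0$. Hence $f_\CC\mapsto\bar f$ is a well-defined full monoidal functor from the image of $\Aa$ in $\CC$ to the category of words in $\CC(q)$. In particular,
\begin{equation}\label{ineq}
\dim\Hom_\CC(w,w')\ge\dim\Hom_{\CC(q)}(w,w').
\end{equation}
Put $\ell'=\ell(q)$. If $\ell'=\ell$, the two sides are equal by \ref{ver}. Then the image of $\Aa$ contains all morphisms between words, and our functor is bijective on morphisms. This gives the equivalence. So it remains to show that $\ell'=\ell$.

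Let $m(\la)$ be the dimension of the endomorphism algebra of the $\g$-module $x_\la$. By \ref{ver}, for $\la\in\Lambda_\ell\cup\partial\Lambda_\ell$ the word $x_\la$ decomposes in $\CC$ as it does over $\g$, with the constituents in $\partial\Lambda_\ell$ deleted. The same holds for $\ell'$ and $\CC(q)$.

(a) \emph{The set $\partial\Lambda_\ell\cap\Lambda_{\ell'}$ is empty.} For $\la$ in it we would have
$$\dim\End_\CC(x_\la)<m(\la)=\dim\End_{\CC(q)}(x_\la),$$
contrary to (\ref{ineq}).

(b) \emph{The set $\partial\Lambda_{\ell'}\cap\Lambda_\ell$ is empty.} Otherwise take $\la$ in it, minimal in the dominance order. All dominant $\mu<\la$ lie in $\Lambda_\ell\cap\Lambda_{\ell'}$. So $\End_\CC(x_\la)$ has dimension $m(\la)$, and $\End_{\CC(q)}(x_\la)$ has dimension $m(\la)-1$.

In $\CC(q)$, the identity of $x_\la$ factors through a sum of words $x_\mu$ with $\mu<\la$. Lift this factorization to $\Aa$. We obtain $z=1-\sum g_sh_s$ with $\bar z=0$. But $z_\CC\ne0$, since $V_\la$ occurs in $x_\la$ and in none of these $x_\mu$. Thus the image of $\End_\Aa(x_\la)$ in $\End_\CC(x_\la)$ maps onto $\End_{\CC(q)}(x_\la)$ with non-zero kernel. By dimension, this image is all of $\End_\CC(x_\la)$, and the kernel is a one-dimensional ideal.

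That ideal is spanned by the projection $e_\CC$ onto a simple summand $V$ of multiplicity one, for some $e$ in $\Aa$. Since $\bar e=0$, Lemma \ref{eval} gives $\tr(e)=0$. In $\CC$, however, this trace is a composite $\mathbf 1\to V\ot x_\la^*\to\mathbf 1$. Both arrows are non-zero by the zigzag identities, and the middle object is semisimple and contains $\mathbf 1$ exactly once. So the trace is non-zero, a contradiction.

To finish, write $\Lambda_\ell=\{y\le n\}$ and $\partial\Lambda_\ell=\{y=n+1\}$, where $y=\langle\cdot,\theta_\ell^\vee\rangle$. The numbers $y(\varpi_i)$ are positive integers with greatest common divisor $1$. So, for large $n$ and each $i$, the set $\partial\Lambda_\ell$ contains a weight within a bounded distance of the ray through $\varpi_i$. In particular it is non-empty, and (a) shows that $\ell'$ is finite. Define $y'$ and $n'$ for $\ell'$ in the same way.

If $y=y'$, then (a) and (b) give $n=n'$, so $\ell=\ell'$. Otherwise $y$ and $y'$ are not proportional. Let $c_-<c_+$ be the least and the greatest of the ratios $y'(\varpi_i)/y(\varpi_i)$. Applied near the corresponding rays, (a) and (b) give
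$$n'\le c_-n+O(1),\qquad c_+n\le n'+O(1),$$
with constants depending only on $\g$. This is impossible for large $n$.
\end{proof}

We can now pass from $\ell=\infty$ to large $\ell$. Suppose there are categories $\CC_n$ of type $(\g,\ell_n)$, with $\ell_n$ finite and tending to infinity, such that no $\CC_n$ is equivalent to a twist of $\CC(q)$ with $q$ a primitive $2\ell_n$-th root of unity.

Fix a non-principal ultrafilter on the indices; ``almost all'' refers to it. Let $k$ be the corresponding ultrapower of $\mathbb C$, an algebraically closed field of characteristic zero. In the ultraproduct of the $\CC_n$, let $\CC_\infty$ be the full subcategory of finite direct sums of the constant sequences $V_\la$, $\la\in P^+$. For fixed $\la$ and $\mu$, the product $V_\la\ot V_\mu$ decomposes classically in almost all $\CC_n$. Dualities pass to the ultraproduct. So $\CC_\infty$ has type $(\g,\infty)$ over $k$.

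By Theorem \ref{infty}, $\CC_\infty\simeq\CC(q)^\omega$ for some $q=(q_n)\in k^*$, and $\ell(q_n)\to\infty$ along the ultrafilter. If $q\ne1$, choose its sign so that almost no $q_n$ has finite odd order. Since $P/Q$ is finite, we may take $\omega$ with values in the roots of unity, which lie in $\mathbb C$. Twisting every $\CC_n$ by $\omega^{-1}$, we may assume that $\omega=1$.

The ultraproduct of the fundamental modules at $q_n$ is the fundamental module at $q$. On a fixed word, for almost all $n$, the divided powers that act non-trivially are ordinary powers divided by non-zero scalars. So the morphisms between two fixed words are cut out by the same finitely many linear equations. Hence the category of words in $\CC(q)$ is the ultraproduct of the $\WW(q_n)$, taken word by word. Our equivalence identifies it with the category of words in $\CC_\infty$.

There are only finitely many words of height at most $2N$. On them, this identification consists of finitely many invertible matrices satisfying finitely many polynomial equations. These conditions hold at almost all indices, so $\CC_n$ agrees with $q_n$ on short words for almost all $n$. By Lemma \ref{local}, $\ell(q_n)=\ell_n$ and $\CC_n\simeq\CC(q_n)$ for almost all $n$. In particular $q\ne1$, and by the choice of sign $q_n$ has order $2\ell_n$. This contradicts the choice of the $\CC_n$.

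Twists of pivotal categories are pivotal, and $P=Q$ in types $G_2$, $F_4$ and $E_8$. We have therefore proved:

\begin{thm}\label{main}
For every complex simple Lie algebra $\g$ there is an integer $\ell_0$ with the following property. If $\ell_0\le\ell<\infty$, every category of type $(\g,\ell)$ over $\mathbb C$ is equivalent to $\CC(q)^\omega$, for a primitive $2\ell$-th root of unity $q$ and a class $\omega\in H^3(P/Q,\mathbb C^*)$. In particular it is pivotal, and it admits a braiding after a twist. In types $G_2$, $F_4$ and $E_8$, it is a Galois conjugate of $\CC(e^{\pi i/\ell})$.
\end{thm}

\end{document}
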